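# Radial symmetry of fourth-order ground states, and Rayleigh's conjecture for the clamped plate in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a symmetrization principle for $\int|\Delta u|^2$ on $\mathbb R^N$, $N\ge4$. It applies to sign-changing and vector-valued functions and preserves an arbitrary nonzero integral constraint. It shows that least energy solutions of fourth-order equations and systems are radial, without any maximum principle or cooperativity. It also proves Rayleigh's conjecture for the clamped plate in every dimension $N\ge4$, which settles all remaining cases.

## 1. Introduction

### Previous results

Byeon, Jeanjean and Mariş [7], building on [15], proved that least energy solutions of general second-order elliptic systems are radial. They cut a minimizer by a hyperplane that halves the constraint, and reflect each half. Neither reflection nor Schwarz rearrangement preserves $H^2$, and two basic fourth-order problems have remained open.

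**Ground states.** Consider
$$\Delta^2u-\beta\Delta u+\alpha u=|u|^{p-2}u\quad\text{in }\mathbb R^N,\qquad \alpha>0,\quad 2<p<p^*:=\tfrac{2N}{(N-4)_+}.\tag{1}$$
A ground state is a solution that minimizes $\int(|\Delta u|^2+\beta|\nabla u|^2+\alpha|u|^2)/\|u\|_p^2$. Radial symmetry was known in two situations:

- when $\beta\ge2\sqrt\alpha$, so that (1) is a cooperative system (see [4]);
- when $\beta\ge0$ and $p$ is an even integer, by the Fourier rearrangement of Boulenger–Lenzmann [5] and Lenzmann–Sok [12]. For $N\ge8$ there is no such $p$.

Lenzmann and Weth [13] showed that symmetry can fail for $\beta<0$, and expected that it does not fail for $\beta\ge0$. For $\Delta^2u=g(u)$ with a general nonlinearity and $N\ge5$, least energy solutions were constructed by Mederski and Siemianowski [16].

**The clamped plate.** Rayleigh's conjecture, made for the plane in 1877, says that the ball minimizes the first clamped eigenvalue of $\Delta^2$ among sets of given volume. Nadirashvili [17] proved it for $N=2$, and Ashbaugh–Benguria [1] for $N=2,3$. Their two-ball method gives only a nonsharp bound for $N\ge4$ [2]. Suragan [19] and Dai–Sun–Zhang [9] recently settled $N=4,5$. The cases $N\ge6$ were open. Bucur and Laugesen [6] conjectured more generally that the ball minimizes the clamped quotient $\|\Delta u\|_q/\|u\|_p$.

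### New results

Write $S=S^{N-1}$, let $d\theta$ be its area measure, and put $d\sigma=d\theta/|S|$. Let $X$ be either $H^2(\mathbb R^N;\mathbb R^m)$ or, if $N\ge5$,
$$\mathcal D^{2,2}=\{u\in L^{2N/(N-4)}(\mathbb R^N;\mathbb R^m):\ \nabla u\in L^{2N/(N-2)},\ D^2u\in L^2\}.$$
In both spaces $C_c^\infty$ is dense and $\|\Delta u\|_2=\|D^2u\|_2$. Integrals without a domain are over $\mathbb R^N$.

**Theorem 1 (symmetrization).** *Let $N\ge4$ and $u\in X$. Let $H:\mathbb R^m\to\mathbb R$ be Borel, with $H(0)=0$, $H(u)\in L^1$ and $\int H(u)\ne0$. There are a Borel set $R\subset\mathbb R^N$ and a measurable family of radial functions $v_\theta\in X$, defined for a.e. $\theta\in S$, with the following properties.*

*(a) $\int H(v_\theta)=\int H(u)$ for a.e. $\theta$, and $\int_{\mathbb R^N\setminus R}H(u)=0$.*

*(b) For every Borel $K\ge0$ that is nondecreasing in its second argument,*
$$\int_S\int K(v_\theta,|\nabla v_\theta|)\,dx\,d\sigma\le\int_RK(u,|\nabla u|)\,dx .$$
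*Equality holds if $K$ does not depend on that argument.*

*(c) $\int_S\|\Delta v_\theta\|_2^2\,d\sigma\le\|\Delta u\|_2^2$. The inequality is strict unless $u$ is radial about some point.*

**Theorem 2 (symmetry of minimizers).** *Let $N\ge4$ and $\lambda\ne0$. Let $K$ be as in (b), and let $F,H:\mathbb R^m\to\mathbb R$ be Borel and vanish at $0$. Assume either that $F\ge0$, or that $H\ge0$ and $F\ge0$ on $\{H=0\}$. Then every minimizer of*
$$E(u)=\int|\Delta u|^2+K(u,|\nabla u|)+F(u)\qquad\text{subject to}\qquad\int H(u)=\lambda,$$
*among the $u\in X$ for which each term is integrable, is radial about some point.*

**Corollary 3.** *Let $N\ge4$ and $\beta\ge0$. The following functions are radial about some point.*

1. *Every real or complex ground state of (1), for every $\alpha>0$ and $2<p<p^*$.*
2. *Every optimizer of the Gagliardo–Nirenberg inequality $\|u\|_p\le C\|\Delta u\|_2^a\|u\|_2^{1-a}$, for $2<p<p^*$.*
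3. *Every minimizer in $H^2$ of $\int\frac12|\Delta u|^2+\frac\beta2|\nabla u|^2-G(u)$ with prescribed $\|u\|_2>0$.*
4. *For $N\ge5$, every minimizer of $\int\frac12|\Delta u|^2-G(u)$ on the Pohozaev set*
$$\mathcal M=\Big\{u\in X\setminus\{0\}:\ G(u)\in L^1,\ (N-4)\|\Delta u\|_2^2=2N\textstyle\int G(u)\Big\}.$$

*Here $G:\mathbb R^m\to\mathbb R$ is any Borel function with $G(0)=0$.*

Item 4 is the counterpart of [7] for the system $\Delta^2u=\nabla G(u)$. It includes all the ground states of [16].

For an open set $\Omega$ with $0<|\Omega|<\infty$, let $\Omega^*$ be a ball of the same volume, and set
$$\Gamma_{p,\tau}(\Omega)=\inf_{0\ne u\in H_0^2(\Omega)}\frac{E_\tau(u)}{\|u\|_p^2},\qquad E_\tau(u)=\int|\Delta u|^2+\tau|\nabla u|^2 .$$

**Theorem 4 (clamped plates).** *Let $N\ge4$. Suppose that $\tau=0$ and $1\le p<p^*$, or that $\tau\ge0$ and $1\le p\le2$. Then*
$$\Gamma_{p,\tau}(\Omega)\ge\Gamma_{p,\tau}(\Omega^*).$$
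*Equality implies that $\Omega$ is a ball up to a null set.*

The case $p=2$, $\tau=0$, together with [1, 17], proves **Rayleigh's conjecture in every dimension**. For $N\ge4$ the theorem also covers plates under tension and the case $q=2$ of the Bucur–Laugesen conjecture.

Theorem 1 is false for $N=2$ (Section 8). We do not decide it for $N=3$.

### Method

Instead of halving the constraint by a hyperplane, we divide it equally among disjoint half-lines, one in each direction. These are the gradient lines of a convex function (Section 2). An integration by parts bounds the Hessian energy from below by one-dimensional energies on the half-lines (Section 3). Each half-line, reparametrized by volume, then gives a radial function with no larger energy (Section 4).

The first step is a form of needle decomposition; see Klartag [11], and Cavalletti–Manini [8] for transport to infinity. Its discrete version is a signed variant of the partitions in [3]. The second step uses the divergence structure of Newton tensors (Reilly [18]). For half-lines issuing from one point it reduces to a known comparison between $\Delta$ and its radial part; see [14].

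Throughout, $n=N-1$.

## 2. Dividing an integral equally among half-lines

We use two standard facts.

*Alexandrov's theorem* [20, Theorem 14.25]. A convex function $h$ on $\mathbb R^N$ is twice differentiable at a.e. $x$. This means that it has a second-order Taylor expansion at $x$ and
$$\partial h(y)\subset\nabla h(x)+D^2h(x)(y-x)+o(|y-x|).$$
The matrix $D^2h$ is the density of the absolutely continuous part of the distributional Hessian.

*The area formula* holds for a map that is differentiable at every point of a Borel set, since the set is a countable union of sets on which the map is Lipschitz [10, 3.1.8 and 3.2.5].

In this section $N\ge2$, and $f\in L^1(\mathbb R^N)$ satisfies $\int f=1$. The function $f$ may change sign.

**Lemma 5.** *There is a convex $\psi:\mathbb R^N\to\mathbb R$ such that $\nu:=\nabla\psi$ has length $1$ a.e. and*
$$\int_{\{\nu\in A\}}f\,dx=\sigma(A)\qquad\text{for every Borel }A\subset S.\tag{2}$$

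*Proof.* First take distinct $\theta_1,\dots,\theta_k\in S$ and numbers $\alpha_i>0$ with sum $1$. For $p$ in the simplex $\{p_i\ge0,\ \sum p_i=1\}$, put
$$C_i(p)=\{x:\ p_ie^{x\cdot\theta_i}>p_je^{x\cdot\theta_j}\text{ for all }j\ne i\},\qquad m_i(p)=\int_{C_i(p)}f .$$
The cells partition $\mathbb R^N$ up to finitely many hyperplanes. Hence $\sum m_i=1$, and each $m_i$ is continuous by dominated convergence. Also $m_i(p)=0$ if $p_i=0$.

Let $\delta_i=(\alpha_i-m_i)_+$ and $\delta=\sum\delta_i$. By Brouwer's theorem, the map
$$p\mapsto\Big(\frac{p_i+\delta_i(p)}{1+\delta(p)}\Big)_i$$
has a fixed point. At that point $\delta_i=p_i\delta$. If $\delta>0$, then $m_i<\alpha_i$ when $p_i>0$, and $m_i=0<\alpha_i$ when $p_i=0$. This contradicts $\sum m_i=1$. So $\delta=0$, which gives $m_i=\alpha_i$ and $p_i>0$ for all $i$. Thus the gradient of $\max_i(x\cdot\theta_i+\log p_i)$ pushes $f\,dx$ forward to the measure with mass $\alpha_i$ at $\theta_i$.

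Now let such discrete measures converge weakly to $\sigma$, and normalize the corresponding convex functions to vanish at $0$. They are $1$-Lipschitz, so a subsequence converges locally uniformly to a convex $\psi$. By convexity the gradients converge a.e. Hence $|\nu|=1$ a.e., and $\int\varphi(\nu)f=\int_S\varphi\,d\sigma$ for all $\varphi\in C(S)$. ∎

**Proposition 6.** *The function $\psi$ tends to $+\infty$ at infinity. There are a Borel set $\Theta\subset S$ of full measure and Borel maps $a:\Theta\to\mathbb R^N$ and $\rho_1,\dots,\rho_n:\Theta\to[0,\infty)$ with the following properties. Put*
$$R=\{\nu\in\Theta\},\qquad w_\theta(t)=\prod_{i=1}^n\big(t+\rho_i(\theta)\big).$$

*(i) For $\theta\in\Theta$ and $t>0$ we have $\nu(a(\theta)+t\theta)=\theta$. For every Borel $g\ge0$,*
$$\int_Rg\,dx=\int_\Theta\int_0^\infty g(a(\theta)+t\theta)\,w_\theta(t)\,dt\,d\theta.\tag{3}$$

*(ii) At a.e. point $a(\theta)+t\theta$ of $R$, we have $D^2\psi\,\theta=0$, and the eigenvalues of $D^2\psi$ on $\theta^\perp$ are $1/(t+\rho_i(\theta))$.*

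*(iii) $\int_{\mathbb R^N\setminus R}f=0$, and $|S|\int_0^\infty f(a(\theta)+t\theta)\,w_\theta(t)\,dt=1$ for a.e. $\theta$.*

*Proof.* **The half-lines.** For $\theta\in S$ let $L_\theta=\{x:\theta\in\partial\psi(x)\}$, a closed set. Since $\psi$ is $1$-Lipschitz, for $x\in L_\theta$ and $t>0$ we have
$$\psi(x+t\theta)=\psi(x)+t,\qquad\partial\psi(x+t\theta)=\{\theta\}.\tag{4}$$
For the second assertion, note that any subgradient $\xi$ at $x+t\theta$ satisfies $|\xi|\le1$ and $\xi\cdot\theta\ge1$.

The set $\{\theta:L_\theta\ne\emptyset\}$ is a countable union of compact sets, and it has full measure by (2). So it contains finitely many directions whose convex hull has $0$ in its interior. The corresponding affine minorants show that $\psi$ tends to $+\infty$. From now on we normalize $\min\psi=0$.

Let $Z_c=\{\psi\le c\}$, and let $h_j$ be the support function of the convex body $Z_j$, for $j=1,2,\dots$. By homogeneity, $h_j$ is twice differentiable at a.e. point of $S$. Choose a Borel set $\Theta$ of full measure on which $L_\theta\neq\emptyset$ and all the $h_j$ are twice differentiable.

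Let $\theta\in\Theta$. A point of $L_\theta$ where $\psi=j$ maximizes $x\cdot\theta$ over $Z_j$, so it equals $\nabla h_j(\theta)$. By (4), any two points of $L_\theta$ therefore lie on one line of direction $\theta$. Since $\psi\ge0$,
$$L_\theta=\{a(\theta)+t\theta:\ t\ge0\}$$
for some point $a(\theta)$. Put $\ell(\theta)=\psi(a(\theta))$. This function is Borel, because the sets $\{\theta:L_\theta\cap Z_c\ne\emptyset\}$ are compact.

**The Jacobian.** On $\Theta_j=\{\theta\in\Theta:\ j-1\le\ell(\theta)<j\}$ we have
$$a(\theta)=\nabla h_j(\theta)-(j-\ell(\theta))\,\theta.$$
The ball of center $a(\theta)$ and radius $j-\ell(\theta)$ lies in $Z_j$. Thus $h_j(y)\ge a(\theta)\cdot y+(j-\ell(\theta))|y|$, with equality at $y=\theta$. It follows that
$$D^2h_j(\theta)|_{\theta^\perp}-(j-\ell(\theta))I\ \ge0 .$$
Let $\rho_1(\theta)\le\dots\le\rho_n(\theta)$ be the eigenvalues of this matrix.

The map $\Phi_j(\theta,s)=\nabla h_j(\theta)+s\theta$ is differentiable on $\Theta\times\mathbb R$. For $\theta\in\Theta_j$ and $t=s+j-\ell(\theta)\ge0$, its value is $a(\theta)+t\theta$ and its Jacobian is $w_\theta(t)$. It is injective where $t>0$, by (4). The parameters with $t=0$ form a null set. The area formula, summed over $j$, gives (3).

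**The Hessian.** Fix $j$ and $s$. On the set $\{\theta\in\Theta_j:\ell(\theta)<j+s\}$ we have $\nu(\Phi_j(\theta,s))=\theta$. Let $\theta$ be a density point of this set such that $\psi$ is twice differentiable at $x=\Phi_j(\theta,s)$. Differentiating gives
$$D^2\psi(x)\,(D^2h_j(\theta)+sI)\,\xi=\xi\qquad\text{for }\xi\perp\theta .$$
Also $D^2\psi(x)\theta=0$ by (4). By Fubini's theorem and (3), this covers a.e. $x\in R$ and proves (ii).

Finally, (iii) follows by comparing (2) with (3) applied to $f_\pm\mathbf 1_{\{\nu\in A\}}$. ∎

We regard $w=w_\theta(t)$ also as a function defined a.e. on $R$.

## 3. The Hessian energy controls the half-lines

Let $\psi,\nu,R,w$ be as above. Write $\Pi=I-\nu\otimes\nu$, $u_\nu=\nabla u\cdot\nu$ and $u_{\nu\nu}=D^2u\,\nu\cdot\nu$. For vector-valued $u$, these are taken componentwise.

**Proposition 7.** *Let $N\ge3$ and $u\in X$. Then*
$$\int|D^2u|^2\ \ge\ \int\big(|u_{\nu\nu}|^2+2|\Pi D^2u\,\nu|^2\big)+n\int_Rw^{-2/n}|u_\nu|^2 .\tag{5}$$

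*Proof.* By summation over components, density and Fatou's lemma, we may assume that $u$ is scalar and belongs to $C_c^\infty$.

For a symmetric matrix $A$, let $\sigma_2(A)=\frac12((\operatorname{tr}A)^2-|A|^2)$ and
$$T(A)_{ia}=\tfrac12\,\delta^{ijk}_{abc}A_{jb}A_{kc}.$$
Here $\delta$ is the generalized Kronecker symbol, and repeated indices are summed. For a unit vector $e$, the number $T(A)e\cdot e$ is $\sigma_2$ of the compression of $A$ to $e^\perp$. If $A$ is diagonal in an orthonormal basis, then so is $T(A)$. In particular, $T(A)\ge0$ when $A\ge0$.

Let $\varphi$ be smooth. Integrate by parts first in $x_b$ and then in $x_k$:
$$\int\delta^{ijk}_{abc}\,\varphi_i\varphi_a\,u_{jb}u_{kc}
=-\int\delta^{ijk}_{abc}\,\varphi_{ib}\varphi_a\,u_ju_{kc}
=\int\delta^{ijk}_{abc}\,\varphi_{ib}\varphi_{ka}\,u_ju_c .$$
All other terms vanish by antisymmetry. Since $\delta^{ijk}_{abc}=\delta^{jik}_{cba}$, this says
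$$\int T(D^2u)\nabla\varphi\cdot\nabla\varphi=\int T(D^2\varphi)\nabla u\cdot\nabla u.\tag{6}$$

Apply (6) to mollifications of $\psi$. Their gradients are bounded and converge a.e. to $\nu$. Their Hessians are nonnegative and converge a.e. to $D^2\psi$. Let $M$ be the compression of $D^2u$ to $\nu^\perp$. Dominated convergence on the left and Fatou's lemma on the right give
$$\int\sigma_2(M)\ge\int T(D^2\psi)\nabla u\cdot\nabla u .$$

By Proposition 6(ii), a.e. on $R$ the vector $\nu$ is an eigenvector of $T(D^2\psi)\ge0$, with eigenvalue
$$\sum_{i<j}\frac1{(t+\rho_i)(t+\rho_j)}\ge\binom n2w^{-2/n}.$$
The last step is the arithmetic–geometric mean inequality. Next, $(\operatorname{tr}M)^2\le n|M|^2$ gives $|M|^2\ge\frac2{n-1}\sigma_2(M)$. Therefore
$$\int|M|^2\ge n\int_Rw^{-2/n}u_\nu^2.$$
Since $|D^2u|^2=u_{\nu\nu}^2+2|\Pi D^2u\,\nu|^2+|M|^2$, this proves (5). ∎

## 4. From a half-line to a radial function

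Fix $\rho_1,\dots,\rho_n\ge0$. For $t>0$ define
$$w(t)=\prod_{i=1}^n(t+\rho_i),\qquad r(t)=\Big(N\int_0^tw\Big)^{1/N},\qquad\mu=\frac{r^n}{w}.$$
Thus $r^n\,dr=w\,dt$ and $dt/dr=\mu$. In this section primes denote $d/dt$, and $\eta=1/n$.

**Lemma 8.** *For every $n\ge1$,*
$$\mu'=\frac nr\,z\qquad\text{with}\qquad0\le z\le1-\mu^{1+\eta}.\tag{7}$$
*If all $\rho_i$ vanish, then $\mu\equiv1$. Otherwise $0<\mu<1$ everywhere.*

*Proof.* The function $q=w^{1/n}$ is concave, being a geometric mean of affine functions. By the arithmetic–geometric mean inequality,
$$q'=\frac qn\sum_i\frac1{t+\rho_i}\ge1,$$
with equality only if all $\rho_i$ are equal. Differentiating $\mu=(r/q)^n$ gives $z=1-\mu^{1+\eta}q'$, and hence the upper bound. Concavity gives
$$r^Nq'(t)\le N\int_0^tq^nq'=q(t)^N-q(0)^N .$$
Since $\mu^{1+\eta}=(r/q)^N$, this means $z\ge(q(0)/q(t))^N\ge0$.

In particular $\mu\le1$. If $\mu(t)=1$ for some $t$, then $z(t)=0$, so $q'(t)=1$ and $q(0)=0$. Then all $\rho_i$ vanish. ∎

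Given $U:(0,\infty)\to\mathbb R^m$, define its *radial transform* $v$ by
$$v(y)=U(t)\qquad\text{when }|y|=r(t).$$
For Borel $g\ge0$ and locally absolutely continuous $U$,
$$\int g(v)\,dy=|S|\int_0^\infty g(U)\,w\,dt,\qquad|\nabla v(y)|=\mu(t)|U'(t)|\le|U'(t)|.\tag{8}$$

**Proposition 9.** *Let $N\ge4$. Suppose that $U\in H^2_{\rm loc}(0,\infty)$ and*
$$\mathcal E_w(U):=\int_0^\infty\big(|U''|^2+n\,w^{-2/n}|U'|^2\big)\,w\,dt<\infty .$$
*Then*
$$\int_{\mathbb R^N\setminus\{0\}}|D^2v|^2\le|S|\,\mathcal E_w(U).$$
*If equality holds and $U$ is not constant, then all $\rho_i$ vanish.*

No boundary condition is imposed at $t=0$.

*Proof.* If all $\rho_i$ vanish, the two sides coincide. So assume $0<\mu<1$. Arguing componentwise, assume also that $U$ is scalar. Put
$$k=\frac{1-3\eta}4,\qquad A=1-\mu^4,\qquad B=1-\mu^2,\qquad P=\mu^{2\eta}-\mu^2,$$
and $\xi=U''$, $\zeta=nU'/r$. The hypothesis $N\ge4$ says exactly that $k\ge0$.

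**Step 1: an identity.** We have $v_r=\mu U'$ and, by (7), $v_{rr}=\mu(\mu\xi+z\zeta)$. The two energy densities with respect to $w\,dt$ are therefore
$$e=\xi^2+\eta\mu^{2\eta}\zeta^2,\qquad e_0=v_{rr}^2+\frac n{r^2}v_r^2=\mu^2(\mu\xi+z\zeta)^2+\eta\mu^2\zeta^2 .$$
Let
$$W=nk\,r^{n-1}A\,(U')^2\ \ge0.$$
Using $r'=1/\mu$, $w=r^n/\mu$ and (7), we find
$$\frac{W'}w=k\big[(1-\eta)A\zeta^2-4\mu^4z\zeta^2+2\mu A\xi\zeta\big].$$
Hence
$$e-e_0+\frac{W'}w=A\xi^2+2\mu(kA-\mu^2z)\,\xi\zeta+\big[\eta P-\mu^2z^2+k(1-\eta)A-4k\mu^4z\big]\zeta^2 .$$
Completing the square gives
$$e-e_0+\frac{W'}w=A\Big(\xi+\mu\big(k-\tfrac{\mu^2z}A\big)\zeta\Big)^2+C\zeta^2,\tag{9}$$
where
$$C=\eta P-\frac{\mu^2z^2}A+k\big[(1-\eta)A-k\mu^2A-2\mu^4z\big].$$

**Step 2: $C>0$.** Write $\mu=\exp(-s)$ with $s>0$, and put $c=(1+\eta)/2$. Then
$$0\le z\le2\mu^c\sinh cs,\qquad A=2\mu^2\sinh2s,\qquad P=2\mu^{2c}\sinh\big((1-\eta)s\big).$$
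The function $x\mapsto(\sinh x)/x$ is strictly increasing on $(0,\infty)$. Moreover $c<2$ and $1-\eta-c=2k\ge0$. Therefore
$$\frac{\mu^2z^2}A\le P\,\frac{\sinh^2cs}{\sinh(2s)\sinh((1-\eta)s)}<\frac{c^2}{2(1-\eta)}\,P=\Big(\eta+\frac{2k^2}{1-\eta}\Big)P .$$
Concavity gives $\mu^{2\eta}\le1-\eta+\eta\mu^2$, that is, $P\le(1-\eta)B$. So
$$\eta P-\frac{\mu^2z^2}A>-2k^2B .$$
Also $\sinh cs\le\frac c2\sinh2s$, which gives $2\mu^4z\le c\,\mu^{2+c}A\le cA$. Combining these bounds with $1-\eta-c=2k$,
$$C>k^2\big[(2-\mu^2)A-2B\big]=k^2\mu^2B^2\ge0 .$$

**Step 3: integration.** Since $W\ge0$, identity (9) gives, for $0<t_1<t_2$,
$$\int_{t_1}^{t_2}(e_0+C\zeta^2)\,w\,dt\le\mathcal E_w(U)+W(t_2).$$
As $t\to\infty$ we have $r\sim t$ and $w\sim t^n$. Finiteness of $\mathcal E_w(U)$ thus implies $\int_1^\infty W\,dt/t<\infty$. Let $t_1\to0$, and let $t_2\to\infty$ along a sequence on which $W\to0$. This proves the inequality. It is strict unless $\zeta\equiv0$. ∎

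## 5. Proof of Theorem 1

The equality case will follow from the next lemma, in which $N\ge2$.

**Lemma 10.** *In the setting of Proposition 6, suppose that $\rho_1=\dots=\rho_n=0$ for a.e. $\theta$. Let $u\in W^{1,1}_{\rm loc}(\mathbb R^N;\mathbb R^m)$ be nonconstant. Assume that $\Pi\nabla u=0$ a.e. and that $\nabla u=0$ a.e. outside $R$. Then $u$ is radial about some point.*

*Proof.* Translate so that $\psi(0)=0=\min\psi$. The set $Z_0=\{\psi=0\}$ is null, because $|\nabla\psi|=1$ a.e.

By convexity, the radial slope of $\psi$ at $x$ is at least $\psi(x)/|x|$. Hence $x\mapsto(x/|x|,\psi(x))$ is a locally bi-Lipschitz homeomorphism from $\{\psi>0\}$ onto $S\times(0,\infty)$. In these coordinates, $\Pi\nabla u=0$ says that the derivatives of $u$ along $S$ vanish. Since $S$ is connected, $u=g(\psi)$ a.e. for some $g\in W^{1,1}_{\rm loc}(0,\infty)$.

The set $J=\{g'\ne0\}$ has positive measure, and $\psi^{-1}(J)\subset R$ up to a null set. Recall that $\psi(a(\theta)+t\theta)=\ell(\theta)+t$ with $\ell\ge0$. For Borel $J'\subset J$, the coarea formula and (3) give
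$$\int_{J'}\mathcal H^n(\partial Z_c)\,dc=|\psi^{-1}(J')|=\int_{J'}\int_S(c-\ell(\theta))_+^n\,d\theta\,dc .$$
So for some $c>0$,
$$\mathcal H^n(\partial Z_c)=\int_S(c-\ell(\theta))_+^n\,d\theta\le|S|\,c^n.\tag{10}$$

On the other hand, $Z_c\supset Z_0+\overline B_c\supset\overline B_c$, where $B_c$ is the centered ball of radius $c$. The isoperimetric inequality now forces the convex body $Z_c$ to equal $\overline B_c$. Hence $Z_0=\{0\}$, and (10) gives $\ell=0$ a.e. Thus $a(\theta)=0$ for a.e. $\theta$, so $\psi(x)=|x|$ and $u=g(|x|)$. ∎

**Construction.** Apply Section 2 to $f=H(u)/\int H(u)$. Using a Borel representative of $u$, set
$$U_\theta(t)=u(a(\theta)+t\theta),$$
and let $v_\theta$ be the radial transform of $U_\theta$ for the weight $w_\theta$.

Approximate $u$ in $X$ by smooth functions. By (3), along a subsequence and for a.e. $\theta$, the approximations and their first two derivatives converge in $L^2_{\rm loc}$ on the open half-line. Hence $U_\theta\in H^2_{\rm loc}(0,\infty)$, with $U_\theta'=u_\nu$ and $U_\theta''=u_{\nu\nu}$.

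Property (a) follows from Proposition 6(iii) and (8). Property (b) follows from (3) and (8). Propositions 7 and 9 give
$$\begin{aligned}
\int|D^2u|^2&\ge\int_S\mathcal E_{w_\theta}(U_\theta)\,d\theta+\int_{\mathbb R^N\setminus R}|u_{\nu\nu}|^2+2\int|\Pi D^2u\,\nu|^2\\
&\ge\int_S\int_{\mathbb R^N\setminus\{0\}}|D^2v_\theta|^2\,dy\,d\sigma .
\end{aligned}\tag{11}$$
By (b) and (11), for a.e. $\theta$ the function $v_\theta$ and its derivatives on $\mathbb R^N\setminus\{0\}$ have the integrability required in $X$. A point is removable for Sobolev functions when $N\ge2$. So $v_\theta\in X$, and (11) is the inequality in (c).

**Equality.** Suppose that equality holds in (c). By (a), $v_\theta$ is a nonzero element of $X$, so it is not constant. Proposition 9 then shows that all $\rho_i(\theta)$ vanish for a.e. $\theta$. Moreover, (11) gives
$$\Pi D^2u\,\nu=0\ \text{ a.e.},\qquad D^2u\,\nu=0\ \text{ a.e. outside }R.\tag{12}$$

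For $t\ge0$ let $Y_t(x)=x+t\nu(x)$. By (4), $\nu\circ Y_t=\nu$. Monotonicity of $\nabla\psi$ gives $|Y_t(x)-Y_t(y)|\ge|x-y|$. Thus $|Y_t^{-1}(A)|\le|A|$ for every Borel set $A$, and composition with $Y_t$ is a contraction on every $L^q$. By density of smooth functions,
$$\nabla u\circ Y_t-\nabla u=\int_0^t(D^2u\,\nu)\circ Y_s\,ds\qquad\text{a.e.}$$
The maps $Y_s$ preserve $\Pi$ and the set $\{\nu\notin\Theta\}$. So (12) implies that $\Pi\nabla u=\Pi(\nabla u\circ Y_t)$ a.e., and that $\nabla u=\nabla u\circ Y_t$ a.e. outside $R$.

With $q=2N/(N-2)$, for every $L>0$ we have
$$\|\nabla u\circ Y_t\|_{L^q(B_L)}\le\|\nabla u\|_{L^q(\{|x|\ge t-L\})}\longrightarrow0\qquad\text{as }t\to\infty.$$
Therefore $\Pi\nabla u=0$ a.e., and $\nabla u=0$ a.e. outside $R$. Lemma 10 shows that $u$ is radial about some point. ∎

## 6. Symmetry of minimizers

**Proof of Theorem 2.** Apply Theorem 1 to a minimizer $u$. We have $F(u)\ge0$ a.e. outside $R$. This is clear if $F\ge0$. If instead $H\ge0$, then (a) gives $H(u)=0$ a.e. outside $R$, and the hypothesis on $F$ applies.

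Apply (b) to $K$, $F_+$ and $F_-$. Together with (a), this shows that a.e. $v_\theta$ is admissible. Using (c),
$$E(u)\le\int_SE(v_\theta)\,d\sigma\le E(u).$$
So equality holds in (c), and $u$ is radial about some point. ∎

**Proof of Corollary 3.** Complex-valued functions correspond to $m=2$.

For item 1, take $K=\beta|\nabla u|^2$, $F=\alpha|u|^2$ and $H=|u|^p$.

For item 2, let $u$ be an optimizer and put $\alpha=\frac{1-a}a\|\Delta u\|_2^2/\|u\|_2^2$. By the weighted arithmetic–geometric mean inequality, $u$ minimizes $\|\Delta v\|_2^2+\alpha\|v\|_2^2$ among functions with the same $L^p$ norm. Theorem 2 applies.

For item 3, take $K=\beta|\nabla u|^2$, $F=-2G$ and $H=|u|^2$.

For item 4 we use scaling, as in [7]. On $\mathcal M$ the action equals $\frac2N\|\Delta u\|_2^2$, and $\int G(u)>0$. Let $u$ be a minimizer on $\mathcal M$. Suppose that $v\in X$ satisfies $\int G(v)=\int G(u)$ and
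$$s^4:=\|\Delta v\|_2^2/\|\Delta u\|_2^2<1.$$
Then $v(\cdot/s)\in\mathcal M$, and its action is $s^N$ times that of $u$. This is impossible. So $u$ minimizes $\|\Delta v\|_2^2$ at fixed $\int G(v)$, and Theorem 2 applies with $F=K=0$ and $H=G$. ∎

## 7. The clamped plate

Fix $p$ and $\tau$ as in Theorem 4. Let $B(V)$ be the centered ball of volume $V$, and put $\gamma(V)=\Gamma_{p,\tau}(B(V))>0$. By scaling, $\gamma$ is strictly decreasing. If $\tau=0$, then
$$\gamma(V)=\gamma(1)V^{-\kappa},\qquad\kappa=\frac2p-\frac{N-4}N>0,$$
so $\gamma$ is also convex in that case.

A radial function may be supported on a union of annuli, so we first close the gaps between them.

**Lemma 11.** *Let $v\in H^2(\mathbb R^N)$ be radial, with $0<V=|\{v\ne0\}|<\infty$. Then $E_\tau(v)\ge\gamma(V)\|v\|_p^2$. Equality implies that $\{v\ne0\}=B(V)$ up to a null set.*

*Proof.* The radial profile of $v$ is $C^1$ on $(0,\infty)$. The open set
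$$I=\{s>0:\ (v(s),v'(s))\ne(0,0)\}$$
differs from $\{s>0:v(s)\ne0\}$ by a countable set. Let $(\alpha_j,\beta_j)$ be its components. Let $v_j$ equal $v$ on the $j$-th component and zero elsewhere. Then $v_j\in H^2_{\rm loc}(0,\infty)$, because $v$ and $v'$ vanish at every positive endpoint.

Define $b_j\in[0,\alpha_j]$ by
$$b_j^N=N\int_{(0,\alpha_j)\setminus I}s^n\,ds.$$
Apply Section 4 with $w(t)=(t+b_j)^n$ and $U(t)=v_j(t+b_j)$. Then $|S|\,\mathcal E_w(U)=\int|D^2v_j|^2$, and the radial transform is
$$\tilde v_j(y)=v_j\big((|y|^N+b_j^N)^{1/N}\big).$$
By (8) and Proposition 9, $\tilde v_j$ is equimeasurable with $v_j$. Its gradient and Hessian have no larger $L^2$ norms than those of $v_j$. The Hessian norm is strictly smaller if $b_j>0$.

The function $\tilde v_j$ is supported in the annulus
$$N\int_{I\cap(0,\alpha_j)}s^n\,ds\le|y|^N\le N\int_{I\cap(0,\beta_j)}s^n\,ds .$$
These annuli have disjoint interiors and lie in $\overline{B(V)}$. Hence $\tilde v=\sum_j\tilde v_j$ converges in $H^2(\mathbb R^N)$ and belongs to $H_0^2(B(V))$. Therefore
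$$E_\tau(v)\ge E_\tau(\tilde v)\ge\gamma(V)\|\tilde v\|_p^2=\gamma(V)\|v\|_p^2 .$$
Equality forces all $b_j=0$, so that $v=\tilde v$. ∎

**Proof of Theorem 4.** Let $0\ne u\in H_0^2(\Omega)$, extended by zero, and put $V=|\{u\ne0\}|\le|\Omega|$. We apply Theorem 1 with $X=H^2$ and with a function $H$ that is positive away from $0$. By (a), $u=0$ a.e. outside $R$. Put $V_\theta=|\{v_\theta\ne0\}|$. By (b),
$$\int_SV_\theta\,d\sigma=V,\qquad\int_S\|v_\theta\|_p^p\,d\sigma=\|u\|_p^p .$$
By (b), (c) and Lemma 11,
$$E_\tau(u)\ge\int_SE_\tau(v_\theta)\,d\sigma\ge\int_S\gamma(V_\theta)\,\|v_\theta\|_p^2\,d\sigma.\tag{13}$$
We choose $H$ according to the case.

- If $p\le2$, take $H(s)=\mathbf 1_{\{s\ne0\}}$. Then $V_\theta=V$ for a.e. $\theta$, and we apply Jensen's inequality to $x\mapsto x^{2/p}$.
- If $\tau=0$, take $H(s)=|s|^p$. Then $\|v_\theta\|_p=\|u\|_p$ for a.e. $\theta$, and we apply Jensen's inequality to $\gamma$.

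In both cases (13) yields
$$E_\tau(u)\ge\gamma(V)\|u\|_p^2\ge\gamma(|\Omega|)\|u\|_p^2 .$$
This is the asserted inequality.

Suppose that $\Gamma_{p,\tau}(\Omega)=\gamma(|\Omega|)$. Since $|\Omega|<\infty$ and $p<p^*$, the embedding $H_0^2(\Omega)\subset L^p$ is compact, so the infimum is attained by some $u$. For this $u$ all the inequalities above are equalities. Thus $V=|\Omega|$, and $u$ is radial about some point by Theorem 1(c). Equality then holds in Lemma 11 for a translate of $u$. So, up to null sets, $\{u\ne0\}$ is a ball of volume $|\Omega|$ contained in $\Omega$. ∎

## 8. Two remarks

**The second-order theorem needs no regularity.** The symmetry theorems of [7, 15] assume that all minimizers are $C^1$. In $W^{1,p}$ our construction removes this assumption from the constrained problem of [7].

Let $N\ge2$ and $1\le p<\infty$. Let $u$ minimize $J(u)=\sum_i\int|\nabla u_i|^p$ in $W^{1,p}(\mathbb R^N;\mathbb R^m)$ subject to $\int G(u)=\lambda\ne0$, where $G$ is Borel and $G(0)=0$. Construct $v_\theta$ as in Section 5, with $H=G$. These functions are admissible, and (3) and (8) give
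$$J(u)\le\int_SJ(v_\theta)\,d\sigma=\sum_i\int_R\mu^p\,|\nabla u_i\cdot\nu|^p\le J(u).$$
By Lemma 8, equality forces all the hypotheses of Lemma 10. Hence $u$ is radial about some point.

**Theorem 1 fails for $N=2$.** Choose $\chi\in C_c^\infty(\mathbb R^2)$ equal to $1$ exactly on the closed unit disc, and let $u(x)=\chi(x)(x,1)\in\mathbb R^3$. Let $H$ be the indicator of $\{(z,1):|z|<\varepsilon\}$. Let $g(z,1)=|z|^{-2}$ on the annulus $\{(z,1):\varepsilon<|z|<1\}$, and let $g=0$ elsewhere in $\mathbb R^3$. Then $\int g(u)=2\pi\log(1/\varepsilon)$.

Suppose that a family $v_\theta$ as in Theorem 1 exists. By (b), a.e. $v_\theta$ takes values in the image of $u$. By (a), its profile visits the set $\{H=1\}$, and it tends to $0$ at infinity. So it crosses the annulus. Since $\|\Delta v_\theta\|_2^2\ge2\pi\int_0^\infty|\partial_rv_\theta|^2\,dr/r$, the Cauchy–Schwarz inequality gives
$$2\pi\log\frac1\varepsilon\le2\pi\int_0^\infty|\partial_rv_\theta|\,g(v_\theta)^{1/2}\,dr\le\|\Delta v_\theta\|_2\Big(\int g(v_\theta)\Big)^{1/2}.$$
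Averaging in $\theta$ and using (b) and (c), we get $\|\Delta u\|_2^2\ge2\pi\log(1/\varepsilon)$. This is false for small $\varepsilon$.

For $N=3$, the only step in the proof of Theorem 1 that is unavailable is Proposition 9.
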